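\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\wt}{\widetilde}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\GA}{\mathrm{GA}}
\newcommand{\step}[1]{\smallskip\noindent\underline{Step #1:}}

\begin{document}

\title{Stable classification of Lie foliations by their holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed manifold and $G$ a connected Lie group. We determine which homomorphisms $\pi_1(M)\to G$ are the holonomy of a Lie foliation once $M$ is multiplied by a maximal compact subgroup of $G$ and two spheres. The essential conditions are a finiteness property of the homomorphism and the vanishing of a homology of Novikov type. If $G$ is contractible, we also prove that the holonomy determines the foliation up to stable isotopy. As an application, we construct rigid Lie affine foliations whose holonomy group is the affine group over $\Z[1/N]$, for every $N$ with at least six prime factors. We determine up to an error of one how highly connected their leaves can be.
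\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A Lie $G$-foliation of a closed manifold $M$ is defined by a non-singular Maurer-Cartan form $\omega\in\Omega^1(M,\mathfrak g)$, which we regard as part of the data. Such foliations are the building blocks of Riemannian foliations \cite{Molino}, and their basic invariant is the holonomy homomorphism $h:\pi_1(M)\to G$. Their local deformation theory was developed in \cite{EGN}. For the affine group $\GA$ of the line, Geudens \cite{Geudens} expressed it through Morse-Novikov cohomology and deduced rigidity on closed orientable manifolds of dimension $3$ and $4$, where a classification is available \cite{Caron}, \cite{MT}. This paper addresses the global questions behind these results:
\begin{enumerate}[i)]
\item Which homomorphisms $\pi_1(M)\to G$ are the holonomy of a Lie foliation?
\item To what extent does the holonomy determine the foliation?
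\end{enumerate}
When $M$ is allowed to vary, the first question is Haefliger's realization problem \cite{Hae84}, \cite{Hae02}, \cite{Ghys}.

Two cases are well understood. For $G=\R$, one asks for a nowhere-vanishing closed one-form in a given class. In dimension at least $6$, this was settled by Farrell \cite{Farrell} and Latour \cite{Latour}, see also \cite{Schuetz}. When $h$ has discrete image, one asks for a fibration over $h(\pi_1(M))\backslash G$, and stable fibering theorems apply \cite{CG}, \cite{DWW}, \cite{Steimle}. If the image is dense, there is no base to fiber over. For non-abelian $G$, the literature then offers constructions of examples \cite{Hae84}, \cite{Mei95}, \cite{Mei97}, \cite{HMM} and rigidity theorems under hypotheses on the leaves \cite{Zimmer}, \cite{MN}. We know of no general existence or uniqueness theorem.

We answer both questions after stabilization, the first for every connected $G$ and the second for every contractible $G$.

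\bigskip
Section~\ref{sec:tame} introduces the relevant condition. Put $\pi=\pi_1(M)$ and suppose that $\delta:\wt M\to G$ is an $h$-equivariant map. We call $h$ \emph{tame} if $h(\pi)$ is cocompact and the preimages under $\delta$ of large balls approximate the homotopy type of $\wt M$ uniformly (Def.~\ref{def:tame}). In low degrees this is a property of the group homomorphism alone, which we call \emph{compact presentation}. The remainder is detected by the $\Z\pi$-module
\[
\N_h:=(\Z\pi)^{\mathbb N}\Big/\Big\{(\lambda_j):\ \textstyle\bigcup_j h(\operatorname{supp}\lambda_j)\text{ is bounded in }G\Big\},
\]
which plays the role of the Novikov ring.

Section~\ref{sec:main} contains the main results (see Thm.~\ref{thm:exist} and Thm.~\ref{thm:unique}). A foliation of a product $M\times F$ is said to have holonomy $h$ if its holonomy is the composition of $h$ with $\pi_1(M\times F)\to\pi_1(M)$.

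\medskip\noindent
\textbf{Theorem A.} \emph{Let $G$ be a connected Lie group with maximal compact subgroup $K$, let $M$ be a closed connected manifold and $h:\pi_1(M)\to G$ a homomorphism. The following are equivalent:
\begin{enumerate}
\item For some closed connected manifold $F$, the product $M\times F$ carries a Lie $G$-foliation with holonomy $h$.
\item For all large $n$ and all $l\geq0$, the manifold $M\times K\times S^n\times S^{2l+1}$ carries a Lie $G$-foliation with holonomy $h$.
\item $h$ is tame.
\item The flat $G$-bundle defined by $h$ is topologically trivial, the image of $h$ is cocompact, $h$ is compactly presented, and $H_\bullet(M;\N_h)=0$.
\end{enumerate}}

\medskip\noindent
\textbf{Theorem B.} \emph{Let $G$ be contractible, for instance simply connected and solvable. Two Lie $G$-foliations of a closed connected manifold $M$ with the same holonomy become isotopic on $M\times S^n\times S^1$, for every $n\geq\dim G$.}

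\medskip
Some stabilization is unavoidable. Without it, $K$-theoretic obstructions to existence and to uniqueness appear already for $G=\R$ \cite{Farrell}, \cite{Latour}, \cite{Sikorav}.

Let us call \emph{stable Lie foliation of $M$} a Lie foliation of the product of $M$ with some spheres of positive dimension, whose holonomy factors through $\pi_1(M)$. Two of them are \emph{equivalent} if their pullbacks to some common product of this kind are isotopic. We obtain the following (see Cor.~\ref{cor:class}).

\medskip\noindent
\textbf{Corollary C.} \emph{If $G$ is contractible, the holonomy is a bijection from the equivalence classes of stable Lie $G$-foliations of $M$ to the conjugacy classes of tame homomorphisms $\pi_1(M)\to G$. For any connected $G$, a subgroup is the holonomy group of a Lie foliation of a closed manifold if and only if it is the image of a tame homomorphism defined on the fundamental group of a finite complex.}

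\medskip
So the stable classification depends only on the homotopy type of $M$, and Haefliger's problem for Lie foliations becomes a question about finite complexes.

Section~\ref{sec:affine} shows that this question can be answered in cases where no geometric construction was known. For a non-empty finite set of primes $S$, let $\Gamma_S\subset\GA$ be the group of maps $x\mapsto ax+b$, where $b\in\Z[1/p:p\in S]$ and $a$ is a positive unit of this ring. The holonomy groups of the model foliations in \cite{Geudens} contain a multiplier $a\neq1$ that is an algebraic unit, and Meigniez's examples \cite{Mei95}, \cite{Mei97} arise by enlarging cocompact polycyclic groups. In $\Gamma_S$ all multipliers are rational and all polycyclic subgroups are abelian. Nevertheless, the following holds (see Thm.~\ref{thm:rational} and Prop.~\ref{prop:bound}).

\medskip\noindent
\textbf{Theorem D.} \emph{Let $k\geq2$.
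\begin{enumerate}
\item If $|S|\geq k+4$, then some closed manifold with fundamental group $\Gamma_S$ carries a Lie affine foliation with holonomy group $\Gamma_S$ and dense $k$-connected leaves. It is rigid as a Lie foliation.
\item If $|S|\leq k+2$, then no Lie affine foliation of a closed manifold with holonomy group $\Gamma_S$ has $k$-connected leaves.
\end{enumerate}}

\medskip
We do not decide the case $|S|=k+3$, nor whether $\Gamma_S$ is a holonomy group when $3\leq|S|\leq5$.

Several ideas are borrowed. Tameness is a form of the controlled connectivity of Bieri and Geoghegan \cite{BG}, and the module $\N_h$ is suggested by Brown's finiteness criterion \cite{Brown}. The use of an extra circle goes back to Mather \cite{Mather}. Closing up a foliation by a self-embedding is the idea behind the generalized Reeb components described in \cite{Mei10}.

\section{Tame homomorphisms}\label{sec:tame}

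In this section we define tameness, translate it into homological terms and show that it is necessary. This gives the implications $(1)\Rightarrow(3)\Leftrightarrow(4)$ of Theorem A.

\subsection{Preliminaries}
Throughout, $G$ is a connected Lie group with a left-invariant Riemannian metric, and $B_r$ is the closed ball of radius $r$ about the identity. We fix a diffeomorphism $G\cong K\times\R^d$.

A Maurer-Cartan form $\omega$ on a connected manifold $M$ lifts to the pullback of the left-invariant Maurer-Cartan form of $G$ by a \emph{developing map} $D:\wt M\to G$. It satisfies $D(\gamma x)=h(\gamma)D(x)$, and translating $D$ conjugates $h$. If $M$ is closed and $\omega$ is non-singular, then $D$ is a locally trivial fibration, by Fedida's theorem \cite[Ch.~4]{Molino}.

Now let $X$ be a finite connected CW complex with fundamental group $\pi$, and let $h:\pi\to G$ be a homomorphism. A \emph{control map} is a continuous $h$-equivariant map $\delta:\wt X\to G$. It exists exactly when the flat bundle $(\wt X\times G)/\pi$ has a section, hence always if $G$ is contractible. Let $\wt X_r$ be the largest subcomplex contained in $\delta^{-1}(B_r)$. There is a constant $c$ with $\delta^{-1}(B_r)\subset\wt X_{r+c}$, so the two filtrations can be used interchangeably.

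\begin{defi}\label{def:tame}
Assume that a control map exists and that $G=h(\pi)B_c$ for some $c$.
\begin{enumerate}[i)]
\item $h$ is \emph{tame} if for all $r$ and $i\geq1$ there is $r'$ such that every map $(D^i,S^{i-1})\to(\wt X,\wt X_r)$ is homotopic, relative to $S^{i-1}$, to a map into $\wt X_{r'}$.
\item $h$ is \emph{compactly presented} if for every $r$ there is $r'$ such that any two points of $\wt X_r$ are joined by a path in $\wt X_{r'}$ and every loop in $\wt X_r$ is contractible in $\wt X_{r'}$.
\end{enumerate}
\end{defi}

Any two equivariant maps from a cocompact $\pi$-space to $G$ are at bounded distance from each other. Hence both properties are independent of $\delta$ and invariant under homotopy equivalences of $X$. Property ii) depends only on $\pi$ and $h$. Indeed, for two complexes with fundamental group $\pi$, there are equivariant maps in both directions between the $2$-skeleta of the universal covers, and they are inverse up to equivariant homotopy on the $1$-skeleta. The name is taken from an analogous notion for pseudogroups \cite{Hae02}.

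\subsection{A homological criterion}
Right multiplication by $\gamma\in\pi$ moves all values of $h$ by the same distance, so $\N_h$ is a right $\Z\pi$-module. The proof below adapts the eventual Hurewicz theorem of \cite{Quinn}.

\begin{prop}\label{prop:criterion}
Under the assumptions of Def.~\ref{def:tame}, $h$ is tame if and only if it is compactly presented and $H_\bullet(X;\N_h)=0$.
\end{prop}
\begin{proof}
The cellular chains of $\wt X$ form a finitely generated free $\Z\pi$-module, so
\[
H_\bullet(X;\N_h)=\varinjlim_r\ \prod_{\mathbb N}H_\bullet(\wt X,\wt X_r).
\]
This vanishes if and only if
\begin{equation}\label{eq:ind}
\text{for every $r$ there is $r'$ such that }H_\bullet(\wt X,\wt X_r)\to H_\bullet(\wt X,\wt X_{r'})\text{ is zero.}
\end{equation}
Indeed, if \eqref{eq:ind} fails for some $r$, take a sequence of classes whose $j$-th term survives in $H_\bullet(\wt X,\wt X_{r+j})$.

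Suppose that $h$ is tame. The cases $i=1,2$ give compact presentation. Compressing the cells of $\wt X$ one skeleton at a time, we deform $\wt X$ into some $\wt X_{r'}$ relative to $\wt X_r$. This gives \eqref{eq:ind}.

For the converse, we prove the following by induction on $i\geq1$. For every large $r$ there is $r'$ such that the inclusion factors as $\wt X_r\to Y\to\wt X_{r'}$, where $Y$ is a simply connected complex and $Y\to\wt X$ is $i$-connected. This implies tameness. For $i=1$, compact presentation allows us to obtain $Y$ by attaching $1$-cells and $2$-cells to $\wt X_r$.

For the induction step, take factorizations
\[
\wt X_r\to Y\to\wt X_{r_1}\subset\wt X_{r_2}\to Y'\to\wt X_{r_3},
\]
where $r_2$ is given by \eqref{eq:ind} for $r_1$. Then $H_{i+1}(\wt X,Y)\to H_{i+1}(\wt X,Y')$ is zero. By the relative Hurewicz theorem, so is $\pi_{i+1}(\wt X,Y)\to\pi_{i+1}(\wt X,Y')$. Every element of $\pi_{i+1}(\wt X,Y)$ is therefore represented by a disc that factors through $Y'$. Attaching these discs to $Y$ gives the required complex, with $r'=r_3$.
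\end{proof}

\subsection{The holonomy of a Lie foliation is tame}

\begin{prop}\label{prop:necessary}
Let $M$ and $F$ be closed and connected. If $M\times F$ carries a Lie $G$-foliation with holonomy $h:\pi_1(M)\to G$, then $h$ is tame.
\end{prop}
\begin{proof}
The developing map descends to a locally trivial fibration $D:\wt M\times F\to G$. It is onto, so $h(\pi)$ is cocompact. For $y\in F$, the map $\delta=D(\cdot,y)$ is a control map, and $D$ is at bounded distance from $\delta\circ\mathrm{pr}$. The ball $B_r$ lies in a compact set $G'=K\times(\text{disc})$ whose inclusion in $G$ is a homotopy equivalence. So $D^{-1}(G')\to\wt M\times F$ is a weak equivalence. A disc in $\wt M\times\{y\}$ with boundary in $\delta^{-1}(B_r)\times\{y\}$ can thus be compressed into $D^{-1}(G')$. Now project the homotopy to $\wt M$.
\end{proof}

\begin{ex}
Let $\varphi$ be a diffeomorphism of a closed connected manifold $L$, and let $\eta\in H^1(L;\R)$ be a non-zero class with $\varphi^*\eta=e^\lambda\eta$ and $\lambda\neq0$. These data define a homomorphism $h:\pi_1(\mathbb T_\varphi)\to\GA$ on the mapping torus. The filtration of the universal cover $\wt L\times\R$ is interleaved with the sets $\wt L_r\times[-r,r]$, so $h$ is tame if and only if $\eta:\pi_1(L)\to\R$ is. By Theorem A, the manifold $\mathbb T_\varphi\times S^n\times S^1$ carries a Lie affine foliation for large $n$ as soon as $\eta$ contains a nowhere-vanishing form. In contrast with the models of \cite{Geudens}, this form need not be an eigenvector of $\varphi^*$.
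\end{ex}

\section{Stable existence and uniqueness}\label{sec:main}

This section proves Theorems A and B. Every homomorphism is the holonomy of a Lie foliation on a certain open manifold. We show that tameness produces leafwise isotopies compressing large compact domains of this manifold, and we use them to construct a closed transversal.

\subsection{An open model}\label{subsec:open}
We allow $M$ to have boundary, which will be needed for finite complexes.

\medskip
\noindent\fbox{\parbox{0.97\textwidth}{In \S\ref{subsec:open} and \S\ref{subsec:exist}, $M$ is a compact connected manifold, possibly with boundary, and $h:\pi\to G$ is tame, with smooth control map $\delta$.}}
\medskip

Put $E_0=(\inte\wt M\times G)/\pi$ and $E=E_0\times\R^N$, where $N>2\dim E_0$. The $G$-coordinate is the developing map of a non-singular Maurer-Cartan form $\Omega$ on $E$ with holonomy $h$. An isotopy is \emph{leafwise} if its velocity lies in $\ker\Omega$. Such isotopies preserve $\Omega$.

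The map $(x,g)\mapsto[x,\delta(x)g]$ identifies $\inte M\times G$ with $E_0$. So $E$ is the interior of $M\times K\times D^{n+1}$, where $n+1=d+N$. Let
\[
\Sigma:=\partial(M\times K\times D^{n+1}),
\]
with rounded corners. We fix a collar $\Sigma\times\R\subset E$ of infinity, and write $W_s$ for the compact domain bounded by $\Sigma\times\{s\}$. These domains increase with $s$ and exhaust $E$.

\begin{lemma}\label{lem:homotopy}
There is a smooth homotopy $f_t:E_0\to E_0$ along the leaves, such that $f_0=\mathrm{Id}$ and $f_1(E_0)$ is relatively compact.
\end{lemma}
\begin{proof}
Triangulate $(\wt M\times G)/\pi$ so finely that the lifts of each simplex project to sets of diameter at most $1$ in $G$. We deform the projection $\wt M\times G\to\wt M$ equivariantly, one skeleton at a time, into a map $F$ such that $\operatorname{dist}(\delta F(x,g),g)$ is bounded by a constant $r_i$ on the $i$-skeleton.

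For vertices this is possible by cocompactness. Every $(i+1)$-simplex has a lift lying over $B_{c+1}$, with $c$ as in Def.~\ref{def:tame}. The boundary of this lift is mapped into $\delta^{-1}(B_{r_i+c+1})$. Tameness compresses the lift, relative to its boundary, into $\delta^{-1}(B_{r'})$, with $r'$ independent of the simplex. Since $\pi$ permutes the lifts freely, we can extend equivariantly, and then to the higher skeleta by the homotopy extension property. The process ends because the dimension is finite.

Let $F_t$ be the resulting homotopy. After composing with a homotopy that pushes $M$ off its boundary, and smoothing, we put $f_t[x,g]=[F_t(x,g),g]$.
\end{proof}

\begin{lemma}\label{lem:compress}
For every $s$ there are $s'>s$ and a leafwise isotopy $\Phi_t$ of $E$, supported in a compact subset of $E\setminus W_s$, such that $\Phi_1(W_{s'})\subset\inte W_{s'}$.
\end{lemma}
\begin{proof}
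Choose an embedding $e:E_0\to\R^N$ with bounded image. The maps
\[
\iota_t:E_0\to E:x\mapsto(f_t(x),te(x))
\]
are embeddings, $\iota_0$ is the zero section, and $\partial_t\iota_t$ lies in $\ker\Omega$. Let $C\times D$ be a neighborhood of $W_s$, where $C\subset E_0$ is a compact domain and $D\subset\R^N$ is a closed ball about $0$. Choose $s'$ so that $\inte W_{s'}$ contains $C\times D$, all the sets $\iota_t(C)$, and the closure of $\iota_1(E_0)$. Finally, choose a product $C'\times D'$ of the same kind containing $W_{s'}$.

The velocity of $\iota_t|_{C'}$ extends to a compactly supported time-dependent vector field in $\ker\Omega$. We precede its flow by a compactly supported leafwise isotopy that shrinks the second factor of $C'\times D'$ linearly by a factor $\varepsilon$. For small $\varepsilon$, the concatenation $\Phi'_t$ satisfies
\[
\Phi'_1(W_{s'})\subset\inte W_{s'}\qquad\text{and}\qquad\Phi'_t(C\times D)\subset\inte W_{s'}\ \text{ for all }t.
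\]
Cutting off its velocity gives a leafwise isotopy $\Phi''_t$, supported in $\inte W_{s'}$, that agrees with $\Phi'_t$ on $C\times D$. Put $\Phi_t=(\Phi''_t)^{-1}\Phi'_t$.
\end{proof}

\subsection{Existence}\label{subsec:exist}
The next lemma converts a compression into a contractible loop of hypersurfaces that sweeps across the leaves.

\begin{lemma}\label{lem:loop}
For every $s$ there are $s'>s$ and a smooth family $(\Theta_z)_{z\in\C}$ of diffeomorphisms of $E$, isotopic to the identity and supported in one compact subset of $\Sigma\times(s,\infty)$, such that:
\begin{enumerate}[i)]
\item for $|z|\geq1/2$, the map $\Theta_z$ depends only on $z/|z|$,
\item the map $\Sigma\times S^1\to E:(x,z)\mapsto\Theta_z(x,s')$ is transverse to the foliation.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $s'$ and $\Phi_t$ from Lemma~\ref{lem:compress} and put $W=W_{s'}$. Choose $s<a<s'<b$ such that $\Phi_t$ is supported in a compact subset of $\Sigma\times(a,b)$. Let $\varrho_t$ be the flow of a vector field along the collar lines that points outward on $\Sigma\times(a,b)$ and vanishes elsewhere. All diffeomorphisms below are supported in $\Sigma\times[a,b]$.

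Choose a smooth function $\kappa\geq0$ with $\kappa(0)=1$ and $\kappa(1)=0$, so large in between that $c_u:=\varrho_{-\kappa(u)}\Phi_u$ maps $W$ into $\inte W$ for all $u\in[0,1]$. Cutting off the velocity of $c_u$ gives an isotopy $\Psi_u$, supported in $\inte W$, such that $c_u=\Psi_u\varrho_{-1}$ near $W$. Thus
\[
c_u=\Psi_u\,\varrho_{-1}\,\Xi_u,
\]
where $\Xi_u$ is the identity near $W$ and $\Psi_0=\Xi_0=\mathrm{Id}$. Let $\lambda:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. Consider the following two paths from $c_u$ to the identity:
\[
P^u_t=\Psi_u\,\varrho_{t-1}\,\Xi_{u(1-\lambda(t))}\,\Psi_{u\lambda(t)}^{-1},\qquad
Q^u_t=\varrho_{-\kappa(u)(1-\lambda(t))}\,\Phi_{u(1-\lambda(t))}.
\]
The loops $(Q^u_t)^{-1}P^u_t$ are homotopic to each other, and for $u=0$ the loop lies in the one-parameter group $\varrho$. Hence $L_t:=(Q^1_t)^{-1}P^1_t$ is a contractible loop.

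For $x$ near $\partial W$ we have
\[
L_t(x)=\Phi_{1-\lambda(t)}^{-1}\big(\Psi_1\varrho_{t-1}(x)\big).
\]
This equals $\varrho_t(x)$ for $t$ near $0$ and $\varrho_{t-1}(x)$ for $t$ near $1$, so it defines a smooth map on $\partial W\times\R/\Z$. Since $\Phi$ is leafwise, this map pulls back $\Omega$ to the same form as the local diffeomorphism $(x,t)\mapsto\Psi_1\varrho_{t-1}(x)$. So it is transverse to the foliation.

Away from $\partial W$, the loop may fail to be smooth at $0\in\R/\Z$. For small $|t|$ we replace $L_t$ by $\varrho_{t-\nu(t)}L_{\nu(t)}$, where $\nu(t)=0$ near $0$ and $\nu(t)=t$ outside a small interval. This does not affect $\partial W$. Put $\Theta_z=L_t$ for $|z|\geq1/2$ and $\arg z=2\pi t$, and extend to $\C$ by a smooth null-homotopy.
\end{proof}

\begin{thm}\label{thm:exist}
For all large $n$ and all $l\geq0$, the closed manifold $\Sigma\times S^{2l+1}$ carries a Lie $G$-foliation whose holonomy is the composition of $h$ with $\pi_1(\Sigma\times S^{2l+1})\to\pi_1(M)$.
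\end{thm}
\begin{proof}
Apply Lemma~\ref{lem:loop} repeatedly to get families $\Theta^0,\dots,\Theta^l$ and levels $s_0<\dots<s_l$, such that $\Theta^i$ is supported in $\Sigma\times I_i$ for disjoint compact intervals $I_i\ni s_i$. Choose an increasing diffeomorphism $\phi$ of $\R$ with $\phi(i)=s_i$ and $I_i\subset\phi\big((i-\frac14,i+\frac14)\big)$. For $z=(z_0,\dots,z_l)$ in the unit sphere of $\C^{l+1}$, put $\sigma(z)=\sum_i i|z_i|^2$ and
\[
j:\Sigma\times S^{2l+1}\to E:(x,z)\mapsto\Theta^0_{z_0}\circ\dots\circ\Theta^l_{z_l}\big(x,\phi(\sigma(z))\big).
\]
This map is homotopic to $(x,z)\mapsto(x,0)$, so $j^*\Omega$ has the required holonomy. It remains to show that $j$ is transverse to the foliation.

If only one coordinate $z_i$ is non-zero, then $\phi(\sigma(z))=s_i$, and transversality follows from Lemma~\ref{lem:loop} ii). We claim that $j$ is a submersion at all other points. The factor $\Theta^i$ has no effect near $(x,z)$ unless $|\sigma(z)-i|<1/4$. So it suffices to find a path through $z$ along which $\sigma$ has non-zero derivative and the one effective factor, if there is any, is constant. We vary the moduli of two non-zero coordinates, keeping their arguments and the other coordinates fixed.

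If no factor is effective, any two non-zero coordinates will do. Suppose that $|\sigma(z)-i|<1/4$. If two coordinates other than $z_i$ are non-zero, we use those. Otherwise, the non-zero coordinates are $z_i$ and one more, say $z_{i'}$. Then $|z_{i'}|^2\leq|\sigma(z)-i|<1/4$, so $|z_i|>1/2$. Hence $\Theta^i_{z_i}$ does not depend on $|z_i|$, and we use $z_i$ and $z_{i'}$.
\end{proof}

If $M$ is closed, then $\Sigma=M\times K\times S^n$. This gives $(3)\Rightarrow(2)$ in Theorem A. As $(2)\Rightarrow(1)$ is trivial, the proof of Theorem A is complete.

\subsection{Uniqueness}

\begin{thm}\label{thm:unique}
Assume that $G\cong\R^d$ as a manifold. Let $\omega_0,\omega_1$ be non-singular Maurer-Cartan forms with the same holonomy $h$ on a closed connected manifold $M$. For $n\geq d$, their pullbacks to $M\times S^n\times S^1$ differ by a diffeomorphism isotopic to the identity.
\end{thm}
\begin{proof}
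Let $D_0,D_1:\wt M\to G$ be $h$-equivariant developing maps. We identify $G$ with $\R^d$ so that the identity corresponds to $0$, and we put $U=M\times\R^{n+1}=M\times G\times\R^{n+1-d}$. Let $E=(\wt M\times G)/\pi\times\R^{n+1-d}$, with its form $\Omega$ as in \S\ref{subsec:open}.

\step{1} There is a smooth path of diffeomorphisms $\Lambda_u:U\to E$ such that $\Omega_u:=\Lambda_u^*\Omega$ is the pullback of $\omega_u$ for $u=0,1$.

Fix $i\in\{0,1\}$ and a complement to $\ker\omega_i$. For $g\in G$ and $x\in\wt M$, let $T_g(x)$ be the endpoint of the horizontal lift, starting at $x$, of the path $t\mapsto D_i(x)(tg)$. Then $T_g$ is an equivariant diffeomorphism, with $T_0=\mathrm{Id}$ and $D_i(T_gx)=D_i(x)g$. The formula
\[
(x,g,z)\mapsto\big([y,D_i(y)g],z\big),\qquad y=T_{tg}^{-1}(x),
\]
defines diffeomorphisms $U\to E$ for $t\in[0,1]$. For $t=1$, the $G$-coordinate of the image is $D_i(x)$, so $\Omega$ pulls back to $\omega_i$. For $t=0$, we get $([x,D_i(x)g],z)$. The last two maps, for $i=0$ and $i=1$, are joined by means of an equivariant homotopy from $D_0$ to $D_1$, which exists because $G$ is contractible.

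\step{2} We construct a loop of contractions that preserve these forms.

The flow $\varrho_t(x,v)=(x,e^tv)$ on $U$ preserves $\Omega_0$ and $\Omega_1$. With $R_u=\Lambda_u^{-1}\Lambda_0$, the flow $\psi^u_t=R_u\varrho_tR_u^{-1}$ preserves $\Omega_u$. Let $W$ be the product of $M$ with a ball about $0$, so large that $\inte W$ contains all the sets $R_u(M\times\{0\})$. Choose $T>0$ such that $\psi^u_{-T}(W)\subset\inte W$ for all $u$. Then choose $T'\geq T$ such that $\varrho_{-T'}\psi^1_{-a}(W)\subset\inte W$ for $0\leq a\leq T$. Concatenate the four paths
\begin{gather*}
\psi^u_{-T}\quad(u:0\to1),\qquad \varrho_{-b}\psi^1_{-T}\quad(b:0\to T'),\\
\varrho_{-T'}\psi^1_{-a}\quad(a:T\to0),\qquad\varrho_{-b}\quad(b:T'\to T).
\end{gather*}
After reparametrization, this is a smooth loop $(c_v)_{v\in[0,1]}$ based at $\varrho_{-T}$. Each $c_v$ maps $W$ into $\inte W$ and preserves $\Omega_{u(v)}$, where $u(v)$ runs from $0$ to $1$ along the first path and equals $1$ afterwards.

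Scaling the time parameter of $\psi$ to zero deforms the loop into the group $\varrho$, so it bounds a disc of diffeomorphisms of $U$. Composing with $\varrho_{-\kappa}$, for a large function $\kappa\geq0$ on the disc that vanishes on its boundary, we arrange that all of them map $W$ into $\inte W$. The isotopy extension theorem with parameters \cite{Palais} now gives a smooth \emph{loop} $\Psi_v$ of diffeomorphisms supported in $\inte W$, such that $\Psi_0=\Psi_1=\mathrm{Id}$ and $c_v=\Psi_v\varrho_{-T}$ near $W$.

\step{3} We pass to the quotient.

Gluing the two boundary components of $W\setminus\inte\varrho_{-T}(W)$ by $\varrho_{-T}$ gives $M\times S^n\times S^1$. Let $\Delta_u$ be the $G$-coordinate of the lift of $\Lambda_u$ to $\wt M\times\R^{n+1}$. The lift of $c_v$ preserves $\Delta_{u(v)}$. Therefore the submersions $\Delta_{u(v)}\circ\wt\Psi_v$ are compatible with the gluing. They define a smooth family of $h$-equivariant submersions
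\[
D'_v:\wt M\times S^n\times S^1\to G
\]
from $D_0\circ\mathrm{pr}$ to $D_1\circ\mathrm{pr}$. We conclude with Moser's argument. There are $\pi$-invariant vector fields $\xi_v$ with $dD'_v(\xi_v)=-\partial_vD'_v$. They descend to the closed manifold $M\times S^n\times S^1$, and the lift of their flow $\varphi_v$ satisfies $D'_v\circ\wt\varphi_v=D'_0$.
\end{proof}

\begin{cor}\label{cor:class}
Corollary C holds.
\end{cor}
\begin{proof}
For contractible $G$, the holonomy map is well defined and onto by Theorem A. It is injective by Thm.~\ref{thm:unique}, applied to a common stabilization of the two foliations. The second statement follows from Prop.~\ref{prop:necessary} and Thm.~\ref{thm:exist}, since every finite complex is homotopy equivalent to a compact manifold with boundary.
\end{proof}

\section{Lie affine foliations with rational holonomy}\label{sec:affine}

This section proves Theorem D. We build a finite complex with fundamental group $\Gamma_S$ on which the inclusion in $\GA$ is tame, and then bound the connectivity of any such example.

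We write $(a,b)$ for the map $x\mapsto ax+b$. A subset of $\GA$ is bounded if $|\log a|$ and $|b|$ are bounded on it. Put $s=|S|$ and $\Gamma=\Gamma_S=A\rtimes Q$, where $A=\Z[1/p:p\in S]$ and $Q\cong\Z^s$ is generated by $S$. Let $h$ be the inclusion in $\GA$, let $\N=\N_h$, and let $\tau=(1,1)$ be the unit translation.

\subsection{A product of trees}
Let $T_p$ be the tree whose vertices are the balls $b+p^j\Z_p\subset\mathbb Q_p$. Such a vertex has \emph{height} $j\log p$. It is joined to its $p$ maximal proper sub-balls, its \emph{children}, and hence to one \emph{parent} of lower height. Put $Z=\prod_{p\in S}T_p$, and let $\ell:Z\to\R$ be the sum of the heights. The group $\Gamma$ acts on $Z$, and $(a,b)$ raises $\ell$ by $\log a$. The action is transitive on vertices, and the stabilizer of $o=(\Z_p)_p$ is $\langle\tau\rangle$.

Hence $\Gamma$ acts freely and cocompactly on the contractible space $\R\times Z$, with control map $(x,z)\mapsto(e^{\ell(z)},x)$. An invariant cell structure is obtained by subdividing $\R$ at $b+a\Z$ over each open cube with top vertex $(a,b)o$. Let $Z(t)$ be the subcomplex of $Z$ spanned by the vertices with $\ell\geq t$. The following is a standard application of Morse theory \cite{BB}, compare \cite{BW}.

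\begin{lemma}\label{lem:presented}
If $s\geq3$, then $h$ is compactly presented.
\end{lemma}
\begin{proof}
For a vertex $v$, let $Z^v$ be the product of the subtrees above $v$. The complex $Z(t)\cup Z^v$ arises from $Z(t)$ by adding finitely many vertices in order of decreasing height. Each addition cones off a join of $s$ finite sets, which is $(s-2)$-connected. These complexes exhaust $Z$, so $Z(t)$ is $(s-2)$-connected, and in particular simply connected. For some constant $c$, we have $\{|\ell|\leq r\}\subset Z(-r-c)$. Moving all coordinates downward retracts $\{\ell\geq-r-c\}$ onto $\{-r-c\leq\ell\leq r\}$. So paths and null-homotopies for $[-r,r]\times\{|\ell|\leq r\}$ exist in $[-r,r]\times\{|\ell|\leq r+c\}$.
\end{proof}

\subsection{A tame complex}
Let $p_0=\min S$ and $S'=S\setminus\{p_0\}$, so that $S'$ consists of odd primes. Put $Z'=\prod_{p\in S'}T_p$. The stabilizer of its base vertex $o'$ is $B=\Z[1/p_0]\rtimes\langle p_0\rangle$. Let $V$ and $V'$ be the free abelian groups on the vertices of $Z$ and $Z'$.

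Let $u_p$ replace the $p$-th coordinate of a vertex by its parent, and let $d_p$ replace it by the sum of its children. These operators commute with $\Gamma$. They satisfy $u_pd_p=p$, and operators at different primes commute. Let $J$ be the ring with generators $u_p,d_p$ for $p\in S'$ and these relations. We grade it by $\deg d_p=-\deg u_p=\log p$, and call an element \emph{positive} if it is a sum of terms of positive degree. Both $V$ and $V'$ are $J$-modules, and therefore so are the groups
\[
U_j:=\Tor_j^{\Z\Gamma}(\N,V').
\]

\begin{lemma}\label{lem:invert}
If $f\in J$ is positive, then $1-f$ acts bijectively on every $U_j$.
\end{lemma}
\begin{proof}
Since $V=\Z[\Gamma/\langle\tau\rangle]$, the groups $\Tor_\bullet(\N,V)$ are the kernel and the cokernel of right multiplication by $1-\tau$ on $\N$. Let $\N^0\subset\N$ consist of the classes of sequences on whose supports $|\log a|$ is bounded. Then $\N/\N^0=\N^+\oplus\N^-$, where $\N^\pm$ is the quotient of $(\Z\Gamma)^{\mathbb N}$ by the sequences on whose supports $\pm\log a$ is bounded above.

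On $\N^0$, multiplication by $1-\tau$ is onto, because every coset $(a,b)\langle\tau\rangle$ has a representative with $0\leq b<a$. It is injective, as one sees from the two extreme terms of an element of $\Z\Gamma$ in each coset. On $\N^\pm$ it is injective, since it is injective on $\Z\Gamma$ and preserves $a$. So $\Tor_\bullet(\N,V)$ is concentrated in degree $0$, where it equals $V^+\oplus V^-$, with
\[
V^\pm=V^{\mathbb N}/\{\text{sequences on whose supports $\pm\ell$ is bounded above}\}.
\]
This identification commutes with all $u_p$ and $d_p$.

The operator $1-f$ is bijective on $V^-$. It is injective because it preserves the lowest term of each element of $V$. It is onto because $v=(1-f)\sum_{i<I}f^iv+f^Iv$, and the last term is supported in $\{\ell\geq0\}$ for large $I$. In the same way, $1-u_{p_0}$ is bijective on $V^+$.

Finally, the chain complex of $T_{p_0}$ gives an exact sequence of $J$-modules $0\to V\to V\to V'\to0$, whose first map is $1-u_{p_0}$. So $U_1$ and $U_0$ are the kernel and the cokernel of $1-u_{p_0}$ on $V^-$, and the other $U_j$ vanish.
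\end{proof}

Let $P$ be the complex of free right $J$-modules with basis $e_I$, for $I\subset S'$, and differential $\partial=\sum_p(1-u_p)\iota_p$. Here $e_I$ is the exterior product of the $e_p$ with $p\in I$, and $\iota_p$ is the contraction. A cube of $Z'$ is determined by its top vertex and its directions, so $P\otimes_JV'$ is the cellular chain complex of $Z'$.

\begin{lemma}\label{lem:algebra}
Let $1\leq m\leq s-3$. There is a complex $C$ of finitely generated free $J$-modules, in degrees $0,\dots,m+1$, such that:
\begin{enumerate}[i)]
\item in degrees at most $m$, it is the direct sum of $P_{\leq m}$ and a free module in degree $m$,
\item $C\otimes_JU_j$ is exact for all $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $p\in S'$, let $H_p=d_p\,e_p\wedge(\cdot)$ and $g_p=p+\partial H_p+H_p\partial$. The chain map $g_p$ is homotopic to multiplication by $p$. It multiplies $e_I$ by $d_p$ if $p\notin I$, and by $p+d_p-d_pu_p$ if $p\in I$. Choose integers $c_q$ with $\sum_{q\in S'}c_q\prod_{p\in S'\setminus\{q\}}p=1$, and put
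\[
f=\sum_{q\in S'}c_q\prod_{p\in S'\setminus\{q\}}g_p.
\]
Then $f$ is homotopic to the identity, say $1-f=\partial H+H\partial$. If $|I|\leq m\leq|S'|-2$, each of the products contains a factor $g_p$ with $p\notin I$. So $f$ multiplies $e_I$ by a positive element. By Lemma~\ref{lem:invert}, $1-f$ is bijective on $P_i\otimes_JU_j$ for $i\leq m$.

Put $C_i=P_i$ for $i<m$, and
\[
C_m=P_m\oplus(P_{m-1}\oplus P_{m-3}\oplus\cdots),\qquad C_{m+1}=P_m\oplus P_{m-2}\oplus\cdots.
\]
The differential vanishes on the bracketed summand, and on $C_{m+1}$ it is
\begin{equation}\label{eq:top}
(x_m,x_{m-2},\dots)\mapsto\big(\partial Hx_m;\ \partial x_m+Hx_{m-2},\ \partial x_{m-2}+Hx_{m-4},\dots\big).
\end{equation}

To check ii), consider the complex $\mathcal R$ that equals $P\otimes_JU_j$ in degrees at most $m$ and has the $m$-cycles in degree $m+1$. Define $H'$ on $\mathcal R$ as $H$ in degrees below $m$, as $\partial H$ in degree $m$, and as $0$ in degree $m+1$. Then $\partial H'+H'\partial=1-f$ is an automorphism of $\mathcal R$, so $\mathcal R$ is exact. Moreover, $(\partial+H')^2=(1-f)+H'^2$ is triangular with bijective diagonal. Hence $\partial+H'$ maps the part of $\mathcal R$ in degrees congruent to $m$ modulo $2$ bijectively onto the other part. This says exactly that \eqref{eq:top} maps $C_{m+1}\otimes_JU_j$ bijectively onto the $m$-cycles of $C\otimes_JU_j$.
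\end{proof}

\begin{prop}\label{prop:complex}
Let $3\leq m\leq s-3$. There is a finite complex $X$ with $\pi_1(X)=\Gamma$ and $(m-1)$-connected universal cover, on which $h$ is tame.
\end{prop}
\begin{proof}
Let $Y$ be the $m$-skeleton of $Z'$, with one $m$-sphere attached at every vertex for each basis element of the extra summand of $C_m$. It is an $(m-1)$-connected $\Gamma$-complex with chain complex $C_{\leq m}\otimes_JV'$. Put $\mathcal E=\R\times T_{p_0}$. This is a contractible $2$-complex on which $B$ acts freely and cocompactly, and $\Gamma$ acts freely and cocompactly on $\mathcal E\times Y$. For each basis element $e$ of $C_{m+1}$, the boundary of $e\otimes o'$ is a $B$-invariant class $c\in H_m(Y)=\pi_m(Y)$.

\step{1} There is a $B$-equivariant map $\varphi:\mathcal E\times S^m\to Y$ that represents $c$ on each sphere.

Let $\mathcal M$ be the space of based maps $S^m\to(Y,o')$ in the class $c$. We need a section of the bundle $\mathcal E\times_B\mathcal M\to\mathcal E/B$. The fiber is connected and the base is an aspherical $2$-complex. So a section exists if and only if the extension of $B$ by $\pi_1(\mathcal M)=\pi_{m+1}(Y)$ splits. Since $Y$ is homotopy equivalent to a wedge of $m$-spheres and $m\geq3$, the group $\pi_{m+1}(Y)$ is killed by $2$. By transfer, it suffices to split the extension over a subgroup of odd index.

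Let $Y_0$ be the part of $Y$ over the product of the balls of combinatorial radius $R$ about the base vertices, with $R$ so large that $Y_0$ carries $c$. It is $B$-invariant and $(m-1)$-connected. Put $N=\prod_{p\in S'}p^R$. The subgroup $B_0=N\Z[1/p_0]\rtimes\langle p_0\rangle$ has odd index $N$ in $B$, and it acts on $Y_0$ through its quotient $\langle p_0\rangle\cong\Z$. The space $\mathcal M_0\subset\mathcal M$ of maps into $Y_0$ is connected, so there is a $\Z$-equivariant map $\R\to\mathcal M_0$. Composing it with a $B_0$-equivariant map $\mathcal E\to\R$ splits the extension over $B_0$.

\step{2} We attach cells.

For each $e$, attach $\Gamma\times_B(\mathcal E\times D^{m+1})$ to $\mathcal E\times Y$ along the equivariant extension of $(y,w)\mapsto(y,\varphi(y,w))$. The result is an $(m-1)$-connected space $\wt X$ with a free $\Gamma$-action, and up to homotopy its quotient $X$ is a finite complex.

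Filter $\wt X$ by the products of $\mathcal E$ with the skeleta of $Y$, followed by $\wt X$ itself. The $i$-th relative homology of this filtration is concentrated in degree $i$, and these groups form the complex $C\otimes_JV'$. We get a spectral sequence
\[
E^1_{ij}=C_i\otimes_JU_j\ \Longrightarrow\ H_{i+j}(X;\N),
\]
whose first differential is that of $C$. By Lemma~\ref{lem:algebra}, $H_\bullet(X;\N)=0$. Since $\Gamma$ is dense in $\GA$, Lemma~\ref{lem:presented} and Prop.~\ref{prop:criterion} show that $h$ is tame.
\end{proof}

\begin{thm}\label{thm:rational}
Part (1) of Theorem D holds.
\end{thm}
\begin{proof}
Apply Prop.~\ref{prop:complex} with $m=k+1$, thicken $X$ to a compact manifold, and apply Thm.~\ref{thm:exist} with $n$ and $l$ large. We get a closed manifold $M$ with $\pi_1(M)=\Gamma$ and $k$-connected universal cover, carrying a Lie affine foliation with holonomy $h$. As $h$ is injective and $\GA$ is contractible, $\wt M$ is the product of a leaf with $\GA$. So the leaves are $k$-connected. They are dense because $\Gamma$ is.

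The foliation is defined by $\omega_1=a^{-1}db$ and $\omega_2=-a^{-1}da$. By \cite[Prop.~B]{Geudens}, it is rigid if $H^1_{\omega_2}(M)=\R[\omega_1]$ and the product with $[\omega_1]$ is injective from $H^1(M)$ to $H^2_{\omega_2}(M)$. Here $H^\bullet_{\omega_2}$ is cohomology with coefficients in the module $\R_a$ on which $(a,b)$ acts by $a$, and $[\omega_1]$ is the class of the cocycle $b$. In degrees at most $2$ we may replace $M$ by $\Gamma$.

Now $H^0(A;\R_a)$ is a non-trivial character of $Q$, the module $H^1(A;\R_a)=\R[b]$ is trivial, and the higher groups vanish. By the Hochschild-Serre spectral sequence, the product with $[b]$ is an isomorphism $H^i(Q;\R)\to H^{i+1}(\Gamma;\R_a)$. Since $H^1(\Gamma;\R)=H^1(Q;\R)$, both conditions hold.
\end{proof}

\subsection{A bound on the connectivity of the leaves}
Let $M$ be a closed connected manifold with a Lie affine foliation whose holonomy group is $\Gamma$. Let $\widehat M$ be the cover with deck group $\Gamma$. The developing map $D:\widehat M\to\GA$ is a trivial fibration, and its fibers are copies of the leaves.

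Triangulate $M$, and let $\sigma_1,\dots,\sigma_r$ be lifts of its simplices. The chain complex $\mathcal C=C_\bullet(\widehat M;\C)$ is free over $\C[A]$, with basis $q\sigma_i$ for $q\in Q$. The \emph{exponents} of an element of $\C[A]$ are the real numbers in its support. Let $\mathbb K$ be the fraction field of $\C[A]$ and let $R=\mathbb K\rtimes Q$, so that $\mathbb K\otimes_{\C[A]}\mathcal C=R^r$.

\begin{lemma}\label{lem:torsion}
The complex $\mathbb K\otimes_{\C[A]}\mathcal C$ is exact.
\end{lemma}
\begin{proof}
Let $\mathcal B\subset R^r$ be the module of boundaries, and suppose that a cycle $z\in\mathcal C$ is not in $\mathcal B$. We write $\|\cdot\|$ for the Euclidean norm on $Q=\Z^s$.

\step{1} There is $c>0$ such that, for all large $t$, the cycle $z$ is homologous to a cycle $z_t$ supported on simplices $(a,b)\sigma_i$ with $|\log a|\leq c$, $b\geq t/c$ and $\|a\|\leq c\log t$.

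Lift the left-invariant vector fields of $\GA$ to $M$. Their flows on $\widehat M$ cover right translations. Since $(1,t)=(t,0)(1,1)(t^{-1},0)$, the right translation by $(1,t)$ is covered by a diffeomorphism that is isotopic to the identity and moves points a distance $O(\log t)$. Take for $z_t$ a simplicial approximation of the image of $z$.

\step{2} We control the boundaries.

For large $\rho$, let $\mathcal S=\{q\in Q:\|q\|\leq\rho,\ |\log q|\leq c_1\}$. Here $c_1$ is a constant independent of $\rho$, chosen so that $S\subset\mathcal S$ and the following holds. Every $a$ as in Step 1 lies in $\mathcal S^j$, where $j=\lceil2c\log t/\rho\rceil$. To see that such a constant exists, divide the segment from $0$ to $a$ in $\R^s$ into $j$ equal parts and round to lattice points. We fix $\rho>4cc_1$.

Let $R_i$ be the $\mathbb K$-span of $\mathcal S^i$. The Rees ring $\bigoplus_iR_i$ is a quotient of a skew polynomial ring over $\mathbb K$ in finitely many commuting variables, so it is Noetherian. Hence $\bigoplus_i\big(\mathcal B\cap(R_i)^r\big)$ is finitely generated. After clearing denominators, we get a finite set $\mathcal W\subset\mathcal B\cap\mathcal C$ such that, for every $i$, the $\mathbb K$-span $\mathcal B_i$ of $\mathcal S^i\mathcal W$ contains $\mathcal B\cap(R_i)^r$. For large $t$, it follows that $z-z_t\in\mathcal B_j$, whereas $z\notin\mathcal B_j$.

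\step{3} We compare exponents.

The set $\mathcal S^j\mathcal W$ has $O(j^s)$ elements, and their coordinates have exponents of size $O(e^{c_1j})$. By Cramer's rule, there is a $\mathbb K$-linear form $\lambda$ with $\lambda(\mathcal B_j)=0$ and $\lambda(z)\neq0$, whose values on the basis are zero or, up to sign, minors in these coordinates. These values have exponents of size $O(j^se^{c_1j})=O(\sqrt t)$. So the exponents of $\lambda(z)$ are $O(\sqrt t)$, while those of $\lambda(z_t)$ are at least $t/c-O(\sqrt t)$. For large $t$, this contradicts $\lambda(z)=\lambda(z_t)\neq0$.
\end{proof}

Let $N=\prod_{p\in S}p$, and let $\xi$ be the character $b\mapsto e^{2\pi ib/N}$ of $A$. For a space $Y$ with a free $A$-action, let $H^\xi_\bullet(Y)$ be the homology of $\C_\xi\otimes_{\C[A]}C_\bullet(Y;\C)$.

\begin{lemma}\label{lem:acyclic}
Each of the sets $\widehat M(t)=D^{-1}\{\log a\geq t\}$ satisfies $H^\xi_\bullet(\widehat M(t))=0$.
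\end{lemma}
\begin{proof}
The flow covering the dilations identifies $\widehat M$, equivariantly for $A$, with the product of $D^{-1}\{a=1\}$ and $\R$. So $H^\xi_\bullet(\widehat M(t))=H^\xi_\bullet(\widehat M)$, and every class is represented on simplices $q\sigma_i$ with $q>0$ as small as we like.

By Lemma~\ref{lem:torsion}, the finite free complex $R^r$ has an $R$-linear contraction $H$. Let $F\in\C[A]$ be a common denominator of the chains $H(\sigma_i)$. Then $qFq^{-1}$ is a denominator of $H(q\sigma_i)$. If $F$ has exponents $b_\nu$ and coefficients $c_\nu$, then
\[
\xi(qFq^{-1})=\sum_\nu c_\nu e^{2\pi iqb_\nu/N}.
\]
This is a non-zero analytic function of the real variable $q$, so it does not vanish for small $q>0$. On the corresponding simplices, the identity $\partial H+H\partial=1$ can therefore be specialized at $\xi$. So every class vanishes.
\end{proof}

\begin{prop}\label{prop:bound}
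The leaves are not $(s-2)$-connected. In particular, part (2) of Theorem D holds.
\end{prop}
\begin{proof}
We first exhibit a persistent class on $\R\times Z$. Since $A/N\Z=\bigoplus_{p\in S}\mathbb Q_p/p\Z_p$, we can write $\xi=\prod_p\xi_p$, where $\xi_p$ is a faithful character of $\mathbb Q_p/p\Z_p$. Define a $0$-cochain on $T_p$ by $\nu_p(b+p^j\Z_p)=\xi_p(b)$ for $j\geq1$, and $0$ otherwise. Its coboundary $\mu_p$ is supported on the edges between the levels $j=0$ and $j=1$. Let $\nu$ be the product of $\nu_{p_0}$ with the $\mu_p$ for $p\in S'$. This $(s-1)$-cochain on $Z$ is $\xi$-equivariant, and its coboundary is $\mu=\prod_p\mu_p$. So $\nu$ is a cocycle on $Z(t')$ for every $t'>0$.

In each $T_p$, take a line formed by two ascending rays from $\Z_p$, passing through $p\Z_p$ and $1+p\Z_p$. The product of these lines is a flat. For $t>0$, let $w$ be the sum of its coherently oriented $s$-cubes whose lowest vertex has $\ell<t$. Then $\partial w$ is a cycle in $Z(t)$, and
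\[
\nu(\partial w)=\mu(w)=\pm\prod_{p\in S}\big(1-\xi_p(1)\big)\neq0.
\]
Lift $\partial w$ to a cellular $(s-1)$-cycle $y$ of $\R\times Z(t)$. Then $y$ is non-zero in $H^\xi_{s-1}(\R\times Z(t'))$ whenever $0<t'\leq t$.

Suppose now that the leaves, and hence $\widehat M$, are $(s-2)$-connected. Then there is an equivariant map $\varphi$ from the $(s-1)$-skeleton of $\R\times Z$ to $\widehat M$. As $\R\times Z$ is contractible, there is also an equivariant map $\psi:\widehat M\to\R\times Z$, and $\psi\varphi$ is equivariantly homotopic to the inclusion. These maps and the homotopy change heights by a bounded amount. By Lemma~\ref{lem:acyclic}, $\varphi(y)$ vanishes in $H^\xi_{s-1}(\widehat M(t-c))$. So $y$ vanishes in $H^\xi_{s-1}(\R\times Z(t-c'))$, with constants $c$ and $c'$ independent of $t$. For $t>c'$, this is a contradiction.
\end{proof}

\end{document}
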